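# Universal level statistics of Floquet random quantum circuits on the scale of the level spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Floquet circuits of Haar-random two-qudit gates are a standard model of many-body quantum chaos. Their spectra are expected to follow the circular unitary ensemble (CUE), but the available derivations are either restricted to times far below the Heisenberg time or rest on uncontrolled saddle-point approximations. We prove this universality in the limit of large qudit dimension $q$. For every fixed connected interaction graph and every ordering of the gates, all correlation functions of the quasi-energies converge to those of the sine process. This includes the oscillating term of the two-level function and the plateau of the spectral form factor. We also prove an optimal local law and eigenstate thermalization for single-qudit observables, with the exact random-matrix variance. The proof shows that a random field on one qudit acts on every narrow spectral window like a full random matrix.

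## 1 Introduction

Chaotic quantum systems are conjectured to share the level statistics of random matrices [1]. Time-periodic random circuits allow this conjecture to be examined in the presence of local interactions. For the brickwork circuit on $L$ qudits, Chan, De Luca and Chalker [2] found the spectral form factor $K(t)=|t|$ as $q\to\infty$ at fixed $L$ and $t$. Liao and Galitski [3] used a replica sigma model to extend this to all gate orderings and lattice dimensions. Their expansion gives the smooth part of the two-level correlation function. It misses the oscillating part and does not apply at separations of order $1/N$, where $N=q^L$.

Later field theories include a second saddle point [4] or reach the Heisenberg time [5], but provide no error bounds. The rigorous results for dual-unitary circuits [6], and for Hamiltonians built from them [7], concern a fixed number of periods in an infinite system. None of these works proves a statement on the scale of the level spacing.

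Such statements are known for Wigner matrices [8], band matrices [9], random regular graphs [10] and polynomials in Wigner matrices [11]. Those ensembles contain at least of order $N$ random parameters. A circuit contains only $O(q^4)=O(N^{4/L})$.

Here we prove full CUE universality for the whole family of Ref. [3], in the limit $q\to\infty$ considered there. We let one qudit undergo Brownian motion, which preserves the ensemble, and compare this local noise with a full Gaussian unitary ensemble (GUE) noise inside a shrinking spectral window. The central fact is that the local noise remains a quantum expander [12] in the window at every scale. This property closes a hierarchy of resolvent estimates, and the hierarchy in turn preserves the property.

Several tools come from earlier work. We use the characteristic flow [13], the power counting for traceless observables of Ref. [14], and a hierarchy of resolvent products in the spirit of Ref. [9]. Comparing Gaussian covariances through Schatten moments and interpolation follows Ref. [15]. The last step follows the relaxation and comparison strategy [8, 16], with eigenvector information as its input, as in Refs. [9, 11].

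Section 2 states the results. Section 3 develops the flow for a generic Floquet ensemble, and section 4 applies it to circuits. Section 5 treats eigenstates, and section 6 concludes. Appendices A and B prove the estimates needed at the start of the flow.

## 2 Diagnostics of spectral statistics and main results

Fix a connected graph with $L\ge2$ vertices and $M$ edges, and fix any ordering of the edges. Each vertex carries $\mathbb C^q$. The Floquet operator is
$$U=u_M\cdots u_1,$$
where the $u_e$ are independent Haar unitaries acting on the two ends of edge $e$. This covers the brickwork and staircase circuits and all their reorderings, in any dimension and with either boundary condition.

Write the eigenvalues as $e^{i\theta_1},\dots,e^{i\theta_N}$ with $\theta_i\in(-\pi,\pi]$, and let $K(t)=\mathbb E|\mathrm{Tr}\,U^t|^2$. The law of $U$ is invariant under multiplication by a phase, so it suffices to look near $\theta=0$. An event holds *with overwhelming probability* if its complement has probability $O(q^{-A})$ for every $A$.

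**Theorem 1.** *For every $k$ and all $\phi_1,\dots,\phi_k\in C_c^\infty(\mathbb R)$,*
$$\Big|\,\mathbb E\prod_{a=1}^k\sum_i\phi_a(N\theta_i)-\mathbb E_{{\rm CUE}(N)}\prod_{a=1}^k\sum_i\phi_a(N\theta_i)\Big|\le Cq^{-1/(600(k+3))},\tag{1}$$
*where $C$ depends on the graph and the $\phi_a$. Hence the $k$-level correlation function of the points $N\theta_i/2\pi$ converges vaguely to*
$$\det\left[\frac{\sin\pi(x_a-x_b)}{\pi(x_a-x_b)}\right]_{a,b=1}^k .$$
*Moreover, for all $0\le\tau_1<\tau_2<\infty$,*
$$\lim_{q\to\infty}\frac1{N^2}\sum_{\tau_1N<t\le\tau_2N}K(t)=\int_{\tau_1}^{\tau_2}\min(\tau,1)\,d\tau.\tag{2}$$

**Theorem 2.** *For every $\epsilon>0$, with overwhelming probability,*
$$\big|\mathrm{Tr}\,U(1-zU)^{-1}\big|\le\frac{q^\epsilon}{1-|z|}\qquad\text{for all }|z|<1.$$

Fix a site $o$. Let $P$ run over a basis of the $q^2-1$ traceless Hermitian operators on $o$, orthonormal for $\mathrm{tr}=N^{-1}\mathrm{Tr}$.

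**Theorem 3.** *Let $0<\delta<1/200$. With overwhelming probability, all eigenvectors $|i\rangle,|j\rangle,|k\rangle,|l\rangle$ of an orthonormal eigenbasis whose quasi-energies lie in a common arc of length $q^\delta/N$ satisfy*
$$\frac N{q^2-1}\sum_P\langle i|P|j\rangle\langle k|P|l\rangle=\delta_{il}\delta_{jk}+O(q^{\delta-1/200}).$$

## 3 Characteristic flow for generic Floquet systems

In this section $U$ is any random unitary on $(\mathbb C^q)^{\otimes L}$ whose law is invariant under left multiplication by unitaries on site $o$. The circuit has this property, since such a unitary can be absorbed into the last gate acting on $o$.

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for unnormalized Schatten norms. The notation $a\lesssim b$ means $a\le C(\log N)^Cb$. If $a$ depends on auxiliary Gaussian matrices, this is meant for each fixed $L^k$ norm over them, with $U$ held fixed. We use two standard facts [17].

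* **(G1)** If a matrix $Z$ of size $N$ is linear in a Gaussian vector, then $\|Z\|\lesssim\max(\|\mathbb EZ^*Z\|,\|\mathbb EZZ^*\|)^{1/2}$.
* **(G2)** If $Z$ is multilinear in boundedly many independent Gaussian vectors, all $L^k$ norms of any seminorm of $Z$ are comparable. For $p\ge2$, $(\mathbb E\|Z\|_p^p)^{1/p}\le C\max_I\|Z_I\|_p$. Here $Z_I$ is the block matrix of coefficients of $Z$, with the vectors in $I$ indexing block rows and the others indexing block columns.

### 3.1 Local and global noise in a spectral window

Let $X=(q^2-1)^{-1/2}\sum_Px_PP$ with independent standard Gaussians $x_P$. Let $H$ be a GUE matrix on $\mathbb C^N$ with $\mathbb E\,HYH=\mathrm{tr}\,Y$. For an expression quadratic in $\xi$, let $\mathbb D$ denote its mean at $\xi=X$ minus its mean at $\xi=H$. Set
$$\mathcal S(Y)=\mathbb D[\xi Y\xi],\qquad\mathcal C(Y)=\mathbb D[\mathrm{Tr}(Y\xi)\,\xi].$$
Then $\mathcal S(1)=0$ and $\mathcal C(1)=-1/N$.

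Let $R(z)=(1-zU)^{-1}$ and $g(z)=R(z)-1$. For $1/N\le\eta\le1$ and $0\le j\le\lceil\log_2N\rceil$, put $z_j=\exp(-\eta-(2^j-1)/N)$, $R_j=R(z_j)$ and $g_j=g(z_j)$. The window is
$$W=\sum_j(1+g_j+g_j^*),\qquad w=\eta W,\qquad n=N\eta.$$
Each summand is a Poisson kernel $\sum_{l\in\mathbb Z}2y/(y^2+(\theta+2\pi l)^2)$ with $y=-\log z_j$. Therefore $w$ increases with $\eta$, and
$$\frac c{\eta+|\theta|}\le W(\theta)\lesssim\frac1{\eta+|\theta|},\qquad 1,\ |R_j|,\ |g_j|\le CW.\tag{3}$$

The noise seen in the window is $V_\xi=\eta^{1/2}W^{1/2}\xi W^{1/2}$. Define
$$T_+=\mathbb D[V_\xi\otimes V_\xi],\qquad T_-=\mathbb D[V_\xi\otimes V_\xi^\top],$$
$$\mathsf S(A)=\mathbb D[V_\xi AV_\xi],\qquad\mathsf C(A)=\mathbb D[\mathrm{Tr}(AV_\xi)V_\xi].$$
These are four arrangements of one tensor, so they have the same Hilbert–Schmidt norm $h$. The operators $T_\pm$ are self-adjoint, and $T_-$ is the matrix of $\mathsf S$. Smallness of $\|T_-\|$ is the expander property.

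Let $(\mathcal M,\mathsf M)$ stand for either $(\mathcal S,\mathsf S)$ or $(\mathcal C,\mathsf C)$. With $A=W^{-1/2}YW^{-1/2}$,
$$\mathsf M(A)=w^{1/2}\mathcal M(Y)w^{1/2},\qquad\mathrm{Tr}(wA)=\eta\,\mathrm{Tr}\,Y.$$

### 3.2 Control functionals

Fix $0<\delta\le1/200$ and set
$$\eta_0=q^{-1/100},\quad\lambda=q^{-1/200},\quad n_*=q^\delta,\quad\eta_*=n_*/N,\quad\mu=\lambda n_*^{-1/2},$$
$$r=2000L+1,\qquad m=2r^3+2r,\qquad\kappa=n_*^{1/(8m+28)}.$$
Thus $\lambda^{r-1}=N^{-10}$. Fix an even $p\ge4$, independent of $q$, with $N^{2/p}\le\kappa$. We take $\eta\in[\eta_*,\eta_0]$. A hat means that $\eta$ is replaced by $\hat\eta=\kappa\eta$. By (3), $\hat W\lesssim W$ and $w\le\hat w\lesssim\kappa w$.

A *word* is a product $Y=F_0\ell_1F_1\cdots\ell_dF_d$ with $d\ge0$. Each factor $F_i$ is some $R_j$ or $g_j$. Each letter $\ell_i$ is one of the following:

* a *blank*, equal to the scalar $\eta$;
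* a *single*, equal to $\eta^{1/2}\xi$, where $\xi$ is an independent copy of $X$ or $H$ used nowhere else;
* one of the two ends of a *chord*, both equal to $\eta^{1/2}\xi$, with $\mathbb D$ applied to this $\xi$.

We require that $Y$, and the part of $Y$ between the ends of each chord, contain a factor $g_j$. The *order* of $Y$ is its number of non-blank letters. To *open* a chord is to write $\mathbb D=\mathbb E_X-\mathbb E_H$, use the triangle inequality and condition on $\xi$.

By (3), $A=W^{-1/2}YW^{-1/2}$ is a product of bounded functions of $U$, a factor $w$ for each blank, and a factor $V_\xi$ for each other letter. We measure words by the seminorms
$$\nu_0(Y)=|\eta\,\mathrm{Tr}\,Y|,\quad\nu_1(Y)=\frac{\|\hat w^{1/2}\mathcal M(Y)\hat w^{1/2}\|_p}\mu,\quad\nu_2(Y)=\frac{\|w^{1/2}\mathcal M(Y)w^{1/2}\|_2}{\mu\sqrt n},$$
for both choices of $\mathcal M$. Note that $\|\mathsf M(A)\|\le\mu\nu_1\lesssim\kappa\|\mathsf M(A)\|_p$. The thresholds at order $k\le m$ are
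$$\vartheta_0=\kappa^{m+3-k},\qquad\vartheta_1=\kappa^{m+3}\vartheta_0,\qquad\vartheta_2=\kappa\vartheta_1 .$$
All of them lie between $\kappa^3$ and $n_*^{1/4}$.

The *control functionals* $\Phi(\eta,U)$ are
$$\frac{\mathrm{Tr}\,T_\pm^p}{\lambda^p},\qquad\frac{h^2}{\lambda^2+\lambda^{12}n^2},\qquad\frac{\mathbb E_{\rm s}\nu_0(Y)^2}{\vartheta_0^2},\qquad\frac{\mathbb E_{\rm s}\nu_1(Y)^p}{\vartheta_1^p},\qquad\frac{\mathbb E_{\rm s}\nu_2(Y)^2}{\vartheta_2^2}.\tag{4}$$
Here $\mathbb E_{\rm s}$ averages over the singles, and $Y$ runs over the words of order at most $m$ with no $H$-single and at most one blank. For such words with exactly two blanks we include only $\mathbb E_{\rm s}\nu_0(Y)^2/(n\vartheta_0^2)$. The number of functionals is $\lesssim1$.

**Proposition 4.** *Suppose that all $\Phi(\eta_0,U)\le1/2$ with overwhelming probability. Then all $\Phi(\eta,U)\le1$ with overwhelming probability, with bounds uniform in $\eta\in[\eta_*,\eta_0]$.*

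The rest of this section proves Proposition 4. In sections 3.3 and 3.4 we fix $(\eta,U)$ such that all $\Phi\le1$. In particular, $\|T_\pm\|\le\lambda$ and $h\le\lambda+\lambda^6n\le2\mu n$.

### 3.3 Estimates at a fixed scale

**Lemma 5.** *Let $\xi\in\{X,H\}$, let $B,C$ be contractions, and let $e_{ab}$ be the matrix units.*

*(a) $\mathrm{Tr}\,w\lesssim n$, $\|V_\xi\|\lesssim1$ and $\|\hat V_X\|\lesssim1$.*

*(b) For any matrix $G$, $\mathbb E|\mathrm{Tr}(GV_\xi)|^2\lesssim\min\{(h+1/n)\|G\|_2^2,\ (\lambda+1/n)\|G\|_1^2\}$.*

*(c) With $Z_{ab}=\mathsf M(Bw^{1/2}e_{ab}C)$, we have $\|\sum_{ab}Z_{ab}^*Z_{ab}\|\lesssim n\mu^2$.*

*(d) For $A=BV_HC$ and $Z=\mathsf M(A)$,*
$$\mathbb E|\mathrm{Tr}(wA)|^2\lesssim1,\qquad\|\mathbb EZ^*Z\|+\|\mathbb EZZ^*\|\lesssim\mu^2,\qquad\mathbb E\|Z\|_2^2\lesssim n\mu^2.\tag{5}$$
*Hence a word with an $H$-single has $\nu_0\lesssim1$ and $\|\mathsf M(A)\|\lesssim\mu$.*

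*(e) A word with a blank has $\nu_0\lesssim n$ and $\nu_1,\nu_2\lesssim\kappa^2n$.*

*Proof.* (a) The bound on $\nu_0(g_j)$ gives $|\mathrm{tr}\,g_j|\le n_*^{-3/4}$, so $\mathrm{tr}\,W\lesssim1$. Next, $\mathbb EV_H^2=w\,\mathrm{tr}\,W$ and $\mathbb EV_X^2=w\,\mathrm{tr}\,W+w^{1/2}\mathcal S(W)w^{1/2}$. Since $\hat W\lesssim W$, also $\mathbb E\hat V_X^2\lesssim\hat w\,\mathrm{tr}\,W+\hat w^{1/2}\mathcal S(W)\hat w^{1/2}$. Use the bound on $\nu_1(g_j)$ and (G1).

(b) For $\xi=H$ the left side equals $\|w^{1/2}Gw^{1/2}\|_2^2/n$. For $\xi=X$ we add
$$\mathrm{Tr}(G^*\mathsf C(G))=\mathrm{Tr}[(G\otimes G^*)T_+],$$
whose modulus is at most both $h\|G\|_2^2$ and $\lambda\|G\|_1^2$.

(c) For $\mathsf S$ and $\mathsf C$ respectively, the sum equals
$$\mathbb D\mathbb D'[\mathrm{Tr}(BwB^*V_{\xi'}V_\xi)\,V_{\xi'}C^*CV_\xi],\qquad\mathbb D\mathbb D'[\mathrm{Tr}(CV_\xi BwB^*V_{\xi'}C^*)\,V_{\xi'}V_\xi].\tag{6}$$
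By (a), (b) and $\|w\|_2^2\lesssim n$, its norm is $\lesssim(nh+1)^{1/2}$. For $n\ge\lambda^{-6}$ this is $\lesssim n\lambda^3\le n\mu^2$. The sum is also positive with trace $\lesssim h^2$. For $n\le\lambda^{-6}$ we have $h^2\le4\lambda^2\le4n\mu^2$.

(d) The covariance of $V_H$ is that of $n^{-1/2}\sum_{ab}\gamma_{ab}w^{1/2}e_{ab}w^{1/2}$ with orthonormal $\gamma_{ab}$. The first bound follows from (b). The second follows from (c) and $\mathsf M(A)^*=\mathsf M(A^*)$. For the third, $\mathbb E\|Z\|_2^2\lesssim h^2/n$. For a word, open all chords and apply (a) and (G1).

(e) Open all chords. Then $\nu_0\le\|A\|\,\mathrm{Tr}\,w$. Expanding one factor $w^{1/2}$ of the blank in matrix units, (c) gives
$$\|\mathsf M(BwC)\|\lesssim\|w^{1/2}\|_2\sqrt n\,\mu\lesssim n\mu.$$
Finally, $\|\mathsf M(BwC)\|_2\le h\|w\|_2\lesssim n^{3/2}\mu$. ∎

### 3.4 Closing the hierarchy

**Lemma 6.** *A word of order $m+1$ or $m+2$, with at most two blanks and no $H$-single, has $\nu_0,\nu_1,\nu_2\lesssim\kappa^2$.*

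*Proof.* Such a word has at least $r^3$ chords or at least $2r$ singles.

*Many chords.* Regard chords as intervals. Either $r$ of them are pairwise disjoint, or $r^2$ of them share a point. In the second case the Erdős–Szekeres theorem gives $r$ chords that are all nested or all mutually crossing. We treat the three possibilities in turn.

* *Nested.* Open the other chords. Then $A$ is obtained by $r$ applications of $\mathsf S$, alternating with multiplications by matrices of norm $\lesssim1$. Hence $\|A\|_2\lesssim\sqrt N\lambda^r$.
* *Crossing.* Open the other chords. Then $A$ is the image of $(B_0\otimes1)T_+(B_1\otimes C_1)\cdots T_+(B_r\otimes C_r)$ under the map $B\otimes C\mapsto BC$, which has norm at most $N$. Hence $\|A\|\lesssim N\lambda^r$.
* *Disjoint.* Open the other chords, except those lying entirely inside one of the $r$ chosen ones. Then $A$ contains $r$ factors $\mathsf S(A_i)$, each from a word of order at most $m$. At most one of these words has two blanks, and its factor is $\lesssim1$. Every other factor is $\lesssim\mu n_*^{1/4}\le\lambda$, by the bound on $\nu_1$ and (G2), or by Lemma 5(d). Hölder's inequality gives $\|A\|\lesssim\lambda^{r-1}$.

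In every case $\|A\|\lesssim N^{-9}$. This suffices because each $\nu_i\lesssim N^3\|A\|$.

*Many singles.* Open all chords and put $Z=\mathsf M(A)$. Let $I$ be any set of at least $r$ singles. We claim that (5) holds for the partial expectation $\mathbb E_I$.

Expand $\mathbb E_I=\prod_{i\in I}(\mathbb D+\mathbb E_H)$. In a term containing some $\mathbb E_H$, open the factors $\mathbb D$ and apply Lemma 5(d). The only other term is a linear image of
$$\mathbb D_I[A\otimes\bar A]=(B_0\otimes\bar B_0)\,T_-\,(B_1\otimes\bar B_1)\cdots T_-\,(B_{|I|}\otimes\bar B_{|I|}),$$
which has norm $\lesssim\lambda^r$. After division by the right sides of (5), the linear maps involved have norm $\lesssim N^5$. This proves the claim, and hence the bounds on $\nu_0$ and $\nu_2$.

For $\nu_1$, apply (G2). Given any set $I$ of singles, either $I$ or its complement has at least $r$ elements. Taking adjoints if necessary, assume that $I$ does. Let $\mathbf Z$ be the block column of coefficients of $Z$ with respect to $I$ alone. Then $Z_IZ_I^*=\mathbb E_{I^c}\mathbf Z\mathbf Z^*$ and $\mathbf Z^*\mathbf Z=\mathbb E_IZ^*Z$. By Jensen's inequality,
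$$\|Z_I\|_p^p\le\mathbb E_{I^c}\|\mathbb E_IZ^*Z\|_{p/2}^{p/2}\lesssim N\mu^p.$$
Thus $\nu_1\lesssim\kappa N^{1/p}\le\kappa^2$. ∎

### 3.5 Evolution of the functionals

Let $X_s$ be the Brownian motion with $X_1$ distributed as $X$. Set
$$dU_s=i\,dX_s\,U_s-\tfrac12U_s\,ds,\qquad U_0=U,\qquad\eta=\eta_0-s/2.$$
Each $U_s$ has the law of $U$. Write $\partial_\xi$ for the derivative along $U\mapsto e^{i\epsilon\xi}U$.

We show that there is $c>0$ such that, whenever all $\Phi\le1$,
$$\mathrm{drift}(\Phi)\le q^{-c}/\eta,\qquad\mathbb E_X|\partial_X\Phi|^2\le q^{-c}/\eta.\tag{7}$$
This implies Proposition 4. Indeed, stop when the first functional reaches $1$ or when $\eta=\eta_*$. Since $\int ds/\eta\le2\log N$, the accumulated drift and the quadratic variation of each $\Phi$ are at most $2q^{-c}\log N$. By the exponential martingale inequality, with overwhelming probability no functional rises by $1/2$.

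Itô's formula and $\dot z_j=z_j/2$ give
$$\partial_\xi R_j=iR_j\xi g_j,\qquad\mathrm{drift}(R_j)=-R_j\,\mathbb E[Xg_jX]\,g_j=-R_j\big(\mathrm{tr}\,g_j+\mathcal S(g_j)\big)g_j.\tag{8}$$
Consequently
$$\partial_\xi W=\eta^{-1/2}W^{1/2}D_\xi W^{1/2},\qquad\|W^{-1/2}\,\mathrm{drift}(W)\,W^{-1/2}\|\lesssim n_*^{-1/2}/\eta.\tag{9}$$
Here $D_\xi$ is self-adjoint and is a sum of $\lesssim1$ terms $\pm i\,aV_\xi b$, with $a\in\{R_j/W,\,g_j^*/W\}$ and $b\in\{g_j/W,\,R_j^*/W\}$.

Each $\Phi$ is an explicit nondecreasing function of $\eta$ times a nonnegative polynomial in the entries of $g_j$, $g_j^*$ and $\hat w$. The explicit factor contributes a nonpositive drift, so we treat it as constant.

**Step 1: evolution of a word.** Let $Y$ be a controlled word, $\nu$ one of its seminorms and $\vartheta$ the threshold, including the factor $\sqrt n$ if there are two blanks. We claim
$$\eta^{1/2}\nu(\partial_XY)\lesssim\vartheta/\kappa,\qquad\eta\,\nu(\mathrm{drift}\,Y)\lesssim\vartheta/\kappa.\tag{10}$$

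By (8), $\eta^{1/2}\partial_XY$ is $i$ times a sum of words with one more single. Likewise, $-\eta\,\mathrm{drift}(Y)$ is a sum of terms with two more letters $\eta^{1/2}X$, averaged over $X$. Write this average as $\mathbb D+\mathbb E_H$. The $\mathbb D$ part is a word with one more chord. All these words have higher order, so they obey (10) by the choice of thresholds or by Lemma 6.

The $\mathbb E_H$ part equals
$$n^{-1}(\eta\,\mathrm{Tr}\,Y')\,Y''.\tag{11}$$
Here $Y'=g\cdots$ is the segment between the new letters, and $Y''=\cdots R\,\eta\,g\cdots$ is the remainder, which has a new blank. After opening the chords that join them, both are words.

If $\nu$ is $\nu_1$ or $\nu_2$, then $Y'$ has at most one blank, so $\nu_0(Y')\lesssim\kappa^{m+3}$. Lemma 5(e) bounds the seminorm of (11) by $\kappa^{m+5}\le\vartheta_1/\kappa$.

If $\nu=\nu_0$, then $Y'$ and $Y''$ have at most three blanks in total. Unless $Y''$ has all three, we get $\kappa^{2m+6}n^{-1/2}\le1$. If it has all three, then $Y$ has two blanks, and Lemma 5(e) gives $\kappa^{m+3}\le\sqrt n$. This proves (10).

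**Step 2: the word functionals.** For $\nu_0$, (7) follows directly from (10).

For $\nu_1$, the functional is increasing in $\hat w$, so the explicit time dependence of $\hat w$ gives a nonpositive drift. Its change through $U_s$ is controlled by $\|\hat V_X\|\lesssim1$:
$$\|\hat w^{-1/2}(\partial_X\hat w)\hat w^{-1/2}\|\lesssim(\kappa\eta)^{-1/2},\qquad\|\hat w^{-1/2}(\mathbb E\,\partial_X^2\hat w)\hat w^{-1/2}\|\lesssim(\kappa\eta)^{-1}.$$
By (10) and Hölder's inequality for Schatten norms, every other Itô term and the quadratic variation rate are $\lesssim(\kappa\eta)^{-1}$.

For $\nu_2$, put $Z=w^{1/2}\mathcal M(Y)w^{1/2}$. Terms that differentiate $Y$ are bounded by (10), and the drift of $W$ by (9). The martingale terms from $W$ are multiples of $\eta^{-1/2}\mathrm{Tr}(D_XZ^*Z)$ and $\eta^{-1/2}\mathrm{Tr}(D_XZZ^*)$. They are small by the trace-norm bound in Lemma 5(b).

The remaining term is $\eta^{-1}\mathbb E_X\mathrm{Tr}(Z^*D_XZD_X)$. Its $\mathbb D$ part is $\lesssim\lambda\|Z\|_2^2/\eta$. Its $\mathbb E_H$ part is
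$$\lesssim\frac{(\mathrm{Tr}\,w)^2\|Z\|^2}{n\eta}\lesssim\frac{n\mu^2\vartheta_1^2}{\eta}=\frac{n\mu^2\vartheta_2^2}{\kappa^2\eta}.$$
Thus (7) holds for all word functionals.

**Step 3: the expander property.** We first note that, for any $a$ and $b$ as in (9),
$$\|\mathsf M(awb)\|_2\lesssim\sqrt n\,\lambda n_*^{-1/4}.\tag{12}$$
Indeed, $W^{1/2}awbW^{1/2}$ is the controlled word $R_i\eta g_j$, its adjoint, or a bounded multiple of
$$\eta R_iR_j^*=\frac\eta{1-z_iz_j}(1+g_i+g_j^*).$$
In each case (12) follows from the bounds on $\nu_2$.

Let $T=T_\pm$. The quantity $\mathrm{Tr}\,T^p$ is a polynomial of degree $2p$ in $W$. By (9) and Lemma 5(b), the drift of $W$ and the martingale term satisfy (7). The other Itô terms are
$$\eta^{-1}\,\mathbb E_X\mathrm{Tr}\big[D^{(\alpha)}_XT^jD_X^{(\beta)}T^{p-j}\big],\qquad0\le j\le p/2.\tag{13}$$
The labels $\alpha,\beta\in\{1,2\}$ specify the tensor factor, with a transpose on the second factor for $T_-$. If $j=0$ then $\alpha\ne\beta$. Again write $\mathbb E_X=\mathbb D+\mathbb E_H$. In the following bounds we omit the factor $\eta^{-1}$.

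*The $\mathbb D$ part.* For $j=0$ it is $\lesssim\lambda\,\mathrm{Tr}\,T^p$. For $j\ge1$, consider the map $G\mapsto\mathbb D[V_\xi^{(\alpha)}GV_\xi^{(\beta)}]$. On the Hilbert–Schmidt class its norm is $\|T_+\|$ or $\|T_-\|$, hence at most $\lambda$. For the operator norm it has norm $\lesssim1$. By Riesz–Thorin interpolation, its norm on the Schatten class of index $p/j$ is $\lesssim\lambda^{2j/p}$. Hölder's inequality bounds the contribution by $\lesssim\lambda^{2/p}\,\mathrm{Tr}\,T^p$.

*The $\mathbb E_H$ part, $j\ge1$.* By Cauchy–Schwarz it is at most
$$\big(\mathbb E\|T^{p/2-1}D_H^{(\alpha)}T\|_2^2\big)^{1/2}\,\big(\mathbb E\|T^{j-1}D_H^{(\beta)}T^{p/2-j+1}\|_2^2\big)^{1/2}.$$
The second factor is $\lesssim\lambda^{p/2}$. For the first,
$$\|\mathbb ED_H^{(\alpha)}T^2D_H^{(\alpha)}\|\lesssim n^{-1}\|\mathrm{Tr}_\alpha(w^{(\alpha)}T^2)\|\lesssim\mu^2,$$
because this partial trace is one of the sums (6) with $B=C=1$, or its transpose. Since $\mathrm{Tr}\,T^{p-2}\le N^{4/p}\lambda^{p-2}$, the contribution is $\lesssim\kappa n_*^{-1/2}\lambda^p$.

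*The $\mathbb E_H$ part, $j=0$.* For $T_+$, use $\|\mathbb EV_H\otimes V_H\|\lesssim1/n$. For $T_-$, the term is a sum of expressions $\pm n^{-1}\mathrm{Tr}[a'wb\,\mathsf S^p(awb')]$. By (12) these are $\lesssim n_*^{-1/4}\lambda^p$.

This proves (7) for $\mathrm{Tr}\,T_\pm^p/\lambda^p$.

**Step 4: the Hilbert–Schmidt norm.** Repeat Step 3 for $h^2=\mathrm{Tr}\,T_-^2$, with $2$ in place of $p$. Only the $\mathbb E_H$ part with $j=1$ needs a different bound. For $\alpha\ne\beta$, the map $G\mapsto\mathbb EV_H^{(\alpha)}GV_H^{(\beta)}$ has norm $\|\mathbb EV_H\otimes V_H\|\lesssim1/n$ on the Hilbert–Schmidt class, which gives $\lesssim h^2/n$. For $\alpha=\beta$, the term is a sum of expressions $\pm n^{-1}\mathrm{Tr}[\mathsf C(a'wb)\,\mathsf C(awb')]$. By (12) these are $\lesssim n_*^{-1/2}\lambda^2$.

This completes the proof of (7) and of Proposition 4. ∎

## 4 Application to Floquet random quantum circuits

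From now on, $a\prec b$ means that for every $\epsilon>0$ and every $k$, the $L^k$ norm of $a$ over all the randomness is $O(q^\epsilon b)$. All quantities below have moments bounded by powers of $N$, so we may discard the complement of an event of overwhelming probability.

### 4.1 Initial scale and local law

**Proposition 7.** *The circuit satisfies the hypothesis of Proposition 4 for every $\delta\in(0,1/200]$. Also, $|\mathrm{Tr}\,g(e^{-y})|\prec1/y$ for $\eta_0\le y\le1$.*

This is proved in appendices A and B. It is the only place where the circuit geometry enters.

*Proof of Theorem 2.* Propositions 4 and 7 give $|\mathrm{Tr}\,g(e^{-y})|\le n_*/y$ with overwhelming probability for each $y\in[\eta_*,1]$. Phase invariance and a polynomially fine net extend this, up to a constant, to all $z$ with $-\log|z|\in[\eta_*,1]$ at once. For $|z|=e^{-y}$ with $y<\eta_*$, we have $|g(z)|\le C(\eta_*/y)W$, where $W$ is the suitably rotated window at scale $\eta_*$. Hence $|\mathrm{Tr}\,g(z)|\lesssim n_*/y$. The maximum principle for $\mathrm{Tr}\,g(z)/z$ covers $|z|\le1/e$. Finally, take $\delta<\epsilon$. ∎

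### 4.2 Relaxation under global noise

Let $B_s$ be Brownian motion on the full unitary group, $dB=i\,dH_s\,B-\frac12B\,ds$ with $B_0=1$. The next lemma is a circular version of Johansson's argument [16].

**Lemma 8.** *Let $(\log N)^2\le\Theta\le N^{1/8}$ and $\sigma=\Theta^4/N$. Let $U$ be a fixed unitary such that $\Delta(z)=\det(1-zU)$ satisfies $|\Delta'/\Delta|\le\Theta/(1-|z|)$ in the unit disc. Then the quasi-energies of $UB_\sigma$ form a determinantal process. For $|\theta-\theta'|\le\Theta^2/N$, its kernel differs from the CUE kernel by $O(N\Theta^{-3})$.*

*Proof.* Let $k$ run over $\mathbb Z+\frac{N-1}2$, and let $l$ run over the $N$ elements of this set with $|l|\le\frac{N-1}2$. Define $c_{kl}$ by $x^k\equiv\sum_lc_{kl}x^l$ modulo the characteristic polynomial of $U$, after multiplying both sides by $x^{(N-1)/2}$.

By Weyl's formula, the irreducible characters at $U$ are $\det[c_{k_il}]$ with $k_1>\dots>k_N$. The heat flow multiplies them by $\exp[-\frac\sigma{2N}(\sum k_i^2-\sum l^2)]$. By the Cauchy–Binet formula, the eigenvalue density of $UB_\sigma$ is therefore proportional to $\det[\psi_l(\theta_j)]\det[e^{il\theta_j}]$, where
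$$\psi_l(\theta)=\sum_ke^{-\sigma(k^2-l^2)/2N}c_{kl}e^{-ik\theta}.$$
The two families are biorthogonal, so the kernel is $\frac1{2\pi}\sum_l\psi_l(\theta)e^{il\theta'}$. The terms with $|k|\le\frac{N-1}2$ give the CUE kernel. The two remaining ranges of $k$ give complex conjugate contributions.

For $k=\frac{N+1}2+a$ and $l=\frac{N-1}2-b$, with $a\geq0$ and $0\le b<N$, reducing $(1-zx)^{-1}$ modulo the characteristic polynomial gives
$$\sum_{a,b}c_{kl}z^a\zeta^b=Q(z,\zeta):=\frac{1-\Delta(\zeta)/\Delta(z)}{\zeta-z}.$$
Also $k^2-l^2=N(a+b+1)+(a+\frac12)^2-(b+\frac12)^2$. Linearize the squares with independent standard Gaussians $\gamma,\gamma'$. The contribution of these $k$ then has modulus at most $\mathbb E\,|\zeta|^{1/2}|Q(z,\zeta)|$, where
$$z=e^{-\sigma/2-i\theta+i\gamma\sigma/\Theta^2},\qquad\zeta=e^{-\sigma/2-i\theta'+\gamma'\sigma/\Theta^2}.$$

If $|\gamma|,|\gamma'|\le\Theta$, then $|z-\zeta|\le C\sigma/\Theta$. The hypothesis gives $|\Delta(\zeta)/\Delta(z)|\le C$ and $|Q|\le C\Theta/\sigma$.

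The complementary event has probability at most $4e^{-\Theta^2/2}$. The hypothesis gives $|\log\Delta|\le\Theta\log N$ on the disc of radius $1-1/N$. As $\Delta$ has degree $N$, it follows that $|\Delta(\zeta)/\Delta(z)|\le CN^{2\Theta}$ for $|\zeta|\le1$. The maximum principle then gives $|Q|\le CN^{2\Theta}/\sigma$ there. So the part of this event with $|\zeta|\le1$ is negligible.

For $|\zeta|>1$, use $|\Delta(\zeta)|=|\zeta|^N|\Delta(1/\bar\zeta)|$ to get
$$|\zeta|^{1/2}|Q|\le\frac C\sigma\Big(1+|\zeta|^N\,\big|\Delta(1/\bar\zeta)/\Delta(z)\big|\Big).$$
The weight $|\zeta|^N$ has mean one, and under it $1/\bar\zeta$ has the original law of $\zeta$. The preceding bounds on the ratio show that this region contributes $O(1/\sigma)$. The total is $O(\Theta/\sigma)=O(N\Theta^{-3})$. ∎

### 4.3 Level correlation functions

*Proof of Theorem 1.* Choose $\delta=1/(200(k+3))$, $\eta=\eta_*$, $n=n_*$ and $\Theta=n^{1/8}$, so that $\sigma=\sqrt n/N$. With overwhelming probability, Lemma 5 applies to $U$ and
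$$h\le2\lambda,\qquad\|\mathsf S(g_0/W)\|\le\lambda.\tag{14}$$

Let $F(U)=\prod_a\mathrm{Tr}f_a(U)$, where $f_a(e^{i\theta})=\phi_a(N\theta)$. Theorem 2 and Lemma 8 give
$$\mathbb EF(UB_\sigma)=\mathbb E_{\rm CUE}F+O(n^{-3/8}).$$
It remains to remove $B_\sigma$. The generator $\frac12\mathbb E_H\partial_H^2$ is bi-invariant, and the invariance of the circuit gives $\mathbb E\,\partial_X^2F(UB_s)=0$. Hence
$$\frac d{ds}\mathbb EF(UB_s)=-\tfrac12\,\mathbb E\,\mathbb D[\partial_\xi^2F(UB_s)].\tag{15}$$

Fix $s\le\sigma$. Let primes refer to $U'=UB_s$, and put
$$a(z)=W^{-1/2}R'(z)W^{-1/2},\qquad b(z)=W^{-1/2}g'(z)W^{-1/2},$$
with $W$ still built from $U$. The matrix martingale inequality [18], applied twice, gives $\|B_s-1\|\prec\sqrt\sigma$ and $\|B_s-1-iH_s\|\prec\sigma$. Therefore
$$\|W^{1/2}(B_s-1)W^{1/2}\|\prec\sqrt{\sigma/\eta}=n^{-1/4},\qquad\|W^{1/2}(B_s-1)W^{1/2}\|_2\prec\sqrt n.$$
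The resolvent identity reads
$$a(z)-R_0/W=b(z)-g_0/W=(R_0U/W)\,W^{1/2}(zB_s-z_0)W^{1/2}\,a(z).\tag{16}$$
At $z=z_0$, a Neumann series gives $\|a(z_0)\|\prec1$.

Now let $|1-z|\le C/N$ and $y=1-|z|>0$. We have
$$R'(z)=R'(z_0)+R'(z_0)\big[(z-z_0)U'+(z-z_0)^2U'^2R'(z)\big]R'(z_0),$$
and $\|R'(z)\|\le1/y$. Together with (14) and (16), this yields
$$\|a(z)\|,\|b(z)\|\prec\eta/y,\qquad\|\mathsf S(b(z))\|\le\lambda+h\|b(z)-g_0/W\|_2\prec\lambda\sqrt n\,\eta/y.\tag{17}$$

Apply the Cauchy–Pompeiu formula to an almost analytic extension of $f_a$ of third order. It writes $\mathrm{Tr}f_a(U')$ as a constant plus integrals of $\mathrm{Tr}\,g'(z)$ and its conjugate over the above $z$. The measures $\rho$ involved satisfy $\int(Ny)^{-3}d|\rho|\le C/N$. Direct differentiation gives
$$\partial_\xi\mathrm{Tr}\,g'=i\eta^{-3/2}\,\mathrm{Tr}(bwaV_\xi),\qquad\mathbb D[\partial_\xi^2\mathrm{Tr}\,g']=-2\eta^{-2}\,\mathrm{Tr}(bwa\,\mathsf S(b)).$$
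By (14) and (17),
$$|\mathbb D[\partial_\xi\mathrm{Tr}f_a\,\partial_\xi\mathrm{Tr}f_{a'}]|\prec Nn^2\lambda,\qquad|\mathbb D[\partial_\xi^2\mathrm{Tr}f_a]|\prec Nn^{5/2}\lambda.$$
The undifferentiated factors obey $|\mathrm{Tr}f_a(U')|\le C\eta^2\|R'(z_0)\|_2^2\prec n$. Integrating (15),
$$|\mathbb EF(UB_\sigma)-\mathbb EF(U)|\prec n^{k+2}\lambda=1/n.$$
This proves (1). The statement on correlation functions follows by inclusion–exclusion over coinciding indices and by density of product test functions.

For (2), put $\hat\phi(\tau)=\frac1{2\pi}\int\phi(x)e^{-i\tau x}dx$. By phase invariance, the covariance of the linear statistics of $\phi(\cdot+x)$ and $\phi$ equals
$$N^{-2}\sum_{t\ne0}K(t)\,|\hat\phi(t/N)|^2e^{ixt/N}.$$
By (1), for each $x$ this has the same limit as in the CUE, where $K(t)=\min(|t|,N)$. Choose $\phi$ with $\hat\phi\ne0$ on $[\tau_1,\tau_2]$. Lévy's continuity theorem gives (2). ∎

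## 5 Eigenstate thermalization

*Proof of Theorem 3.* Take $\eta=\eta_*$. By phase invariance and a union bound, $h\le2\lambda$ holds simultaneously for the $N$ windows centered at multiples of $2\pi/N$. Given an arc of length $\eta$, one of these windows has $W\ge c/\eta$ on it. Every entry of $T_+$ in the eigenbasis is at most $h$ in modulus. Hence
$$\big|\mathbb D[\langle i|\xi|j\rangle\langle k|\xi|l\rangle]\big|\le C\eta\lambda.$$
The GUE mean is $\delta_{il}\delta_{jk}/N$. Multiplying by $N$ gives the claim. ∎

In particular, the reduced density matrix $\varrho_i$ of every eigenstate on any one qudit satisfies $\|\varrho_i-1/q\|_2^2=(1+o(1))\,q/N$. This is the value for a Haar-random state.

## 6 Conclusion

For every fixed connected graph and gate ordering, the Floquet circuit has CUE statistics on the scale of the level spacing as $q\to\infty$. This proves the two-level result of Ref. [3], supplies its missing oscillating term, and extends it to all correlation functions with a power-law error.

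Two restrictions remain. The constants depend on $L$, so the limit $L\to\infty$ at fixed $q$ is not covered. The form factor in (2) is averaged over time, and we do not prove convergence at each individual $t$. The flow itself uses only invariance at one site, so it may also apply to other gate ensembles once the initial estimates are verified for them.

## Appendix A. Two-copy estimate for the Floquet operator

For a set $S$ of sites, let $\Omega_S$ be the projector on $\mathbb C^N\otimes\mathbb C^N$ onto the maximally entangled state of the two copies of $S$. Let $\Omega$ be this projector for all sites. Put $\tau=q^{1/50}$.

**Lemma 9.** *For integers $|t|,|t'|\le\tau$, except when $t=t'$ and $|t|<2L$,*
$$\|\Omega_o(U^t\otimes\bar U^{t'})\Omega_o-\delta_{tt'}\Omega\|\prec\tau^4/q.$$

*Proof.* We regard matrices as multiplication operators on $L^2(\text{gates})\otimes\mathbb C^N\otimes\mathbb C^N$, a viewpoint related to the purified Haar oracle of Ref. [19]. It suffices to prove the bound $O(\tau^4/q)$ on polynomials of degree at most $C\tau$ in the gates and their conjugates, for each fixed $C$. Indeed, $\mathbb E\,\mathrm{Tr}(Z^*Z)^k$ is a sum of $N^2$ matrix elements of $(Z^*Z)^k$ between constant functions. All norms in this proof refer to such subspaces.

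*Splitting a gate.* For a gate $u=u_e$, let $\xi$ be a GUE matrix on its two sites, with $\mathbb E\xi^2=1$. Let $\nabla^{l}_\xi$ and $\nabla^{r}_\xi$ be $-i$ times the derivatives along $e^{i\epsilon\xi}u$ and $ue^{i\epsilon\xi}$. Define
$$\Gamma_e^+=\mathbb E[(\xi\otimes1)\nabla_\xi^{l}],\qquad\Gamma_e^-=-\mathbb E[(\xi\otimes1)\nabla_\xi^{r}].$$
The Leibniz rule and $\mathbb E\,\xi\otimes\bar\xi=\Omega_e$ give
$$\mathbf u=\Omega_e+\Gamma_e^+\mathbf u+\mathbf u\,\Gamma_e^-\qquad\text{for }\mathbf u=u\otimes\bar u.\tag{18}$$
For $\mathbf u=u\otimes1$, the same identity holds without $\Omega_e$.

*Adjacent gates.* Let $x$ be a site in $e$, $e'$ and $S$. Let $B$ be a contraction that acts trivially on the first copy of $x$ and does not depend on $u_e$ or $u_{e'}$. Then
$$\|\Omega_SB\Gamma_e^+\|,\quad\|\Gamma_{e'}^-B\Omega_S\|,\quad\|\Gamma_{e'}^-B\Gamma_e^+\|\ \le\ C\tau^2/q.\tag{19}$$

To see this, factor $\Gamma_e^+=\mathsf L\mathsf V$. Here $\mathsf V\psi=q^{-1}\sum_{ab}e_{ab}\psi\otimes|a\rangle|b\rangle$, with $e_{ab}$ the matrix units of the gate, is an isometry. On its range, $x$ is maximally entangled with part of a new register. The operator $\mathsf L$ is a row of derivatives, with $\mathsf L\mathsf L^*=\mathbb E(\nabla_\xi^{l})^2\le C\tau^2$. Similarly, $\Gamma_{e'}^-=-\mathsf V'^*\mathsf R^*$, with a second register.

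Left and right derivatives commute. Hence
$$\Omega_SB\Gamma_e^+=\mathsf L(\Omega_SB\mathsf V),\qquad\Gamma_{e'}^-B\Gamma_e^+=-\mathsf L(\mathsf V'^*B\mathsf V)\mathsf R^*.$$
Each bracket has norm at most $1/q$, which is the norm of the product of two projectors that maximally entangle $x$ with different partners. The middle bound in (19) follows in the same way after taking adjoints.

*Paths.* Let $t\ge t'\ge0$. Write $U^t\otimes\bar U^{t'}=(U\otimes1)^{t-t'}(U\otimes\bar U)^{t'}$ as a sequence of gates. Consider a path that follows the wires of the circuit forward, from the initial $\Omega_o$ to the final $\Omega_o$. We claim that, up to an error $O(\tau^3/q)$, every gate on the path may be replaced by $\Omega_e$ if it acts on both copies, and by $0$ otherwise.

Let $\Xi_j$ be the product up to the $j$-th gate $\mathbf u_j$ of the path, and let $\Xi_j^0$ be that product with the replacements made. We show by induction that
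$$\Xi_j=\Xi_j^0+\Gamma_j^+\Lambda_j+E_j,\qquad\|\Lambda_j\|\le2,\qquad\|E_j\|\le Cj\tau^2/q.$$
We have $\Xi_j=\mathbf u_jB\,\Xi_{j-1}$. The gates in $B$ do not touch the connecting wire, so (19) applies. Insert (18) and take $\Lambda_j=\mathbf u_jB(\Xi_{j-1}-E_{j-1})$. Every new error term contains one of the products in (19). This completes the induction, and the final $\Omega_o$ removes the last $\Gamma^+$ term by (19). The argument also applies if some gates have already been replaced by $\Omega_e$; at those gates we take $\Lambda_j=0$.

If $t>t'$, the path along site $o$ gives the lemma. If $t=t'\ge2L$, then by connectedness every gate of the $L$-th period lies on some path. Replace these gates one path at a time. Their projectors multiply to $\Omega$, which absorbs all other factors. Adjoints, complex conjugation and exchange of the copies cover all cases with $tt'\ge0$, with error $O(\tau^3/q)$.

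*Opposite signs.* By taking adjoints we may assume $t>0$ and $t'=-s<0$. Write $U=Bu_eB'$, with $u_e$ the last gate on $o$. Apply the path induction along $o$ to $(U^t\otimes1)\Omega_o$. It remains to bound $\Omega_o(B\otimes(U^s)^\top)\Gamma_e^+$.

Move the derivative in $\Gamma_e^+$ to the left. The resulting main term is $O(\tau/q)$, as in (19). Since $\nabla_\xi^{l}U^s=\sum_{j=1}^sU^{s-j}B\xi B^{-1}U^j$, the commutator is, up to sign,
$$\sum_{j=1}^s\Omega_o\big(B\otimes(B^{-1}U^j)^\top\big)\,\Omega_e\,\big(1\otimes(U^{s-j}B)^\top\big).$$
Here $B$ does not act on $o$, and $\Omega_e=\Omega_o\Omega_e$. So each term has norm at most $\|\Omega_o(1\otimes\bar U^{-j})\Omega_o\|=O(\tau^3/q)$. ∎

We now verify the hypothesis of Proposition 4 for $T_\pm$ and $h$ at $\eta=\eta_0$. The operator $\Pi=\Omega_o-\Omega$ is a projector, and
$$\mathbb D[\xi\otimes\bar\xi]=\frac{q^2\Omega_o-1}{q^2-1}-\Omega=\Pi+O(q^{-2}).$$
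The Fourier coefficients of $W$ are $\lesssim e^{-\eta|t|}$, so those with $|t|>\tau$ are negligible. Lemma 9 gives $\|\Pi(W\otimes\bar W)\Pi\|\prec1+\eta^{-2}\tau^4/q\le2$. Hence $\|T_-\|\prec\eta=\lambda^2$, and $\|T_-\|_p\prec\kappa\lambda^2$.

Next, $\|\mathbb D[\xi\otimes\xi]\|\le3/q$. Thus $\|T_+\|\prec(\eta q)^{-1}$ and $h\prec N(\eta q)^{-1}$, while $\lambda^6n=N\eta^4$. All three functionals are therefore $\prec q^{-c}$ for some $c>0$.

## Appendix B. Resolvent words at the initial scale

Here $\eta_0\le\eta\le1$, and $U$ is either the circuit or a CUE matrix. Let $\mathcal E(Y)=q^{-1}1_o\otimes\mathrm{Tr}_oY$. Opening all chords and expanding $R_j=1+g_j$ turns a word into a sum of *monomials*. These are products of factors $g_j$ and letters, with at least one letter between consecutive factors.

**Lemma 10.** *We have $\mathrm{tr}\,W\prec1$ and $\|V_\xi\|\prec1$, and every monomial has $\|Y\|\prec\eta^{-1}$. A monomial that contains some $g_j$ and no letter $H$ has $\|\mathcal E(Y)\|\prec\eta^{-5/2}q^{-1/2}$.*

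*Proof.* Consider a monomial as in the last claim. Its letters act on $o$, so by cyclicity of the partial trace we may assume that it starts with a factor $g$. Write $Y=Y_{<b}\,g_{(b)}\,Y_{>b}$ around its $b$-th factor, for $1\le b\le d$.

Let $G$ be an independent GUE matrix on $o$, so that $\mathbb E\,GYG=\mathcal E(Y)$. Then
$$-i\,\mathbb E_G\,\partial_G\mathcal E(GY)=\sum_{b=1}^d\mathcal E(Y_{<b}R_{(b)})\,\mathcal E(g_{(b)}Y_{>b}).$$
Put $F=\mathcal E(Y)$. The term $b=1$ is $\mathcal E(R_{(1)})F$, where $\mathrm{Re}\,\mathcal E(R_{(1)})\ge\frac12$. Call the sum of the other terms $F'$.

Multiply by $F^*(FF^*)^{k-1}$, take $\mathbb E\,\mathrm{Tr}$ and integrate by parts. In the norm $[Z]=(\mathbb E\|Z\|_{2k}^{2k})^{1/2k}$, Hölder's inequality gives
$$[F]^2\le4k\,[\mathcal E(GY)]\,[\partial_GY]+2[F'][F].\tag{20}$$
The two variances of $\mathcal E(GY)$ in (G1) are $q^{-2}\mathcal E(Y^*Y)$ and $q^{-2}\mathcal E(YY^*)$. Hence $\|\mathcal E(GY)\|\lesssim\|Y\|/q$.

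For $d=1$ we have $F'=0$, $\|Y\|\prec\eta^{-1}$ and $\|\partial_GY\|\prec\eta^{-2}$. Since $k$ is arbitrary, (20) gives $\|F\|\prec\eta^{-3/2}q^{-1/2}$. In particular $\|\mathcal E(W)\|\prec1$, so $\mathrm{tr}\,W\prec1$ and, by (G1), $\|V_\xi\|\prec1$. By (3), every monomial then satisfies $\|Y\|\prec\eta^{-1}$, and hence $\|\partial_GY\|\prec\eta^{-2}$.

For $d\ge2$ we use induction. The term $b=d$ of $F'$ is $\prec\eta^{-1}\cdot\eta^{-3/2}q^{-1/2}$. In the terms with $1<b<d$, both factors obey the induction hypothesis. Now (20) gives the claim. ∎

The next lemma is a one-sided form of the gluing lemma of Ref. [20].

**Lemma 11.** *For large $q$, every holomorphic polynomial $f$ of degree at most $q^{1/4}$ satisfies $\mathbb E_{\rm circuit}|f(U)|^2\le2\,\mathbb E_{\rm CUE}|f(U)|^2$.*

*Proof.* By phase invariance we may take $f=\mathrm{Tr}(A^*U^{\otimes t})$, with $A$ commuting with $S_t$. In dimension $d\ge t$, the Weingarten function is $\mathrm{Wg}=\prod_{i\le t}(d+J_i)^{-1}$, where the $J_i$ are the Jucys–Murphy elements [21]. Hence
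$$\sum_\pi|\mathrm{Wg}(\pi)|\le(d-t)^{-t}\quad(d>t),\qquad\mathbb E_{\rm CUE}|f|^2\ge t!\,(N+t)^{-t}\|A\|_2^2.$$

For the circuit, each gate carries output and input permutations $\pi_e,\pi'_e$, with weight $\mathrm{Wg}(\pi_e^{-1}\pi_e')$ at $d=q^2$. Each of the $2M-L$ internal wires $e\to e'$ contributes $q^{t-|\pi_e^{-1}\pi'_{e'}|}$, where $|\cdot|$ is the transposition length. The external wires contribute at most $\|A\|_2^2$.

The internal wires connect all gates. Keep the factors $q^{-|\cdot|}$ on a spanning tree, bound the others by $1$, and use $\sum_\pi q^{-|\pi|}\le e^{t^2/q}$. This gives $\mathbb E|f|^2\le t!\,N^{-t}e^{CMt^2/q}\|A\|_2^2$. ∎

**Lemma 12.** *A word with all chords opened satisfies $|\eta\,\mathrm{Tr}\,Y|\prec1$ and $|\mathrm{Tr}(YP)|\prec\eta^{-2}$.*

*Proof.* Fix the letters. Let $f(U)$ be either quantity, and put $f_y(U)=f(e^{-y}U)$. Then $f$ is holomorphic, and $f(0)=0$ because $Y$ contains some $g_j$. By Cauchy's estimate on the radius $e^{\eta/2}$, the part of $f^k$ of degree above $q^{1/4}$ is smaller than any power of $1/q$. By Lemma 11 it therefore suffices to treat the CUE.

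On holomorphic polynomials that are homogeneous of degree $t\le N/2$, the Casimir operator $-\mathbb E_H\partial_H^2$ is at least $t(1-t/N)\ge t/2$. Also, $\int_0^1te^{-2ty}dy\ge c$ for $t\ge1$. Up to a negligible error, therefore,
$$\mathbb E|f|^{2k}\le Ck^2\int_0^1\mathbb E\big[|f_y|^{2k-2}\,\mathbb E_H|\partial_Hf_y|^2\big]\,dy.$$
Parseval's identity gives $\mathbb E|f_y|^{2k}\le\mathbb E|f|^{2k}$. Averaging over the letters and using Hölder's inequality,
$$\|f\|_{L^{2k}}^2\le Ck^2\int_0^1\big\|\mathbb E_H|\partial_Hf_y|^2\big\|_{L^k}\,dy+o(1).\tag{21}$$

For $f=\eta\,\mathrm{Tr}\,Y$, the derivative $\partial_Hf_y$ is a sum of terms $\eta^{-1/2}\mathrm{Tr}(vBV_HC)$ with $\|B\|,\|C\|\prec1$. Here $v=\eta FF'/W$ collects the two end factors of the differentiated word. By (3), $|v|^2\le C\eta^2W/(\eta+y)$. Thus
$$\mathbb E_H|\partial_Hf_y|^2\prec\frac1{\eta n}\cdot\frac{\eta^2N}{\eta+y}=\frac1{\eta+y},$$
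and (21) gives $|f|\prec1$. For $f=\mathrm{Tr}(YP)$, the norm bound on monomials and $\mathrm{tr}\,P^2=1$ give $\mathbb E_H|\partial_Hf_y|^2\prec\eta^{-4}$. ∎

*Proof of Proposition 7.* Lemma 12 gives the bound on $\mathrm{Tr}\,g$, and $\nu_0\prec1$ for every word. Now set $\eta=\eta_0$.

For the map $\mathcal C$, we have
$$\mathcal C(Y)=\frac1{q^2-1}\sum_P\mathrm{Tr}(YP)P-\frac YN.$$
The first term is an operator $Z$ on one qudit, so $\|Z\|^2\le q\,\mathrm{tr}\,Z^*Z\prec\eta^{-4}/q$. The second is $\prec(\eta N)^{-1}$.

For the map $\mathcal S$, we have
$$\mathcal S(Y)=\frac{q^2\mathcal E(Y)-Y}{q^2-1}-\mathrm{tr}\,Y.$$
Expand each chord as $\mathbb E_X-\mathbb E_H$. The term with no $H$ is covered by Lemma 10. In any other term, perform one average over $H$ to obtain an expression of the form (11). Its segment $Y'$ contains some $g_j$ by the definition of a word. By Lemmas 10 and 12, this term has norm $\prec(n\eta)^{-1}\le\eta^{-2}q^{-2}$.

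Thus $\|\mathcal M(Y)\|\prec\eta^{-5/2}q^{-1/2}$ for both maps, and $\nu_1,\nu_2\prec\mu^{-1}\eta^{-3}q^{-1/2}\le1$. All thresholds are at least $\kappa^3$. Together with appendix A, this shows that every $\Phi(\eta_0,U)\prec q^{-c}$ for some $c>0$. Markov's inequality completes the proof. ∎
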